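\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[bookmarks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vep}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\disp}{disp}

\begin{document}
\title{Rational Convexity of Spheres and Surfaces in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is a rationally convex topological two-sphere in $\C^2$, and that it can be chosen so that every continuous function on it is a uniform limit of rational functions. We also prove that a compact set in $\C^2$ is homeomorphic to a subset of $\C^2$ with this approximation property if and only if its topological dimension is at most two. The existence statements come from a general theorem about the image of a compact set under a generic homeomorphism of $\C^2$. Its proof uses Freedman's four-dimensional topology to move a two-complex off a periodic complex curve.
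\end{abstract}

\maketitle

\section{Introduction}

This paper has two aims: (i) to show that the two-sphere can be embedded in $\C^2$ as a rationally convex set, and (ii) to determine which compact sets in $\C^2$ can be deformed into sets on which every continuous function is a uniform limit of rational functions. We fix some terminology before stating the results.

For a compact set $X$ in $\C^N$, let $C(X)$ be the algebra of continuous complex-valued functions on $X$. Let $R(X)$ be the uniform closure on $X$ of the quotients $p/q$, where $p$ and $q$ are polynomials and $q$ has no zeros on $X$. The set $X$ is \emph{rationally convex} if through each point outside $X$ there passes an algebraic hypersurface that misses $X$. If $R(X)=C(X)$, then $X$ is rationally convex \cite[Section~1.2]{Stout}. We write $\dim X$ for the topological dimension of $X$. The group $\Homeo(\C^2)$ of homeomorphisms of $\C^2$ is given the topology of uniform convergence on compact sets. It is completely metrizable, so the Baire category theorem applies to it.

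\begin{theorem}\label{sphere}
There is a homeomorphism of $\C^2$ that carries the standard two-sphere onto a rationally convex set $X$ with $R(X)=C(X)$. The same is true for every closed surface topologically embedded in $\C^2$, and in particular for the real projective plane.
\end{theorem}

\begin{theorem}\label{characterization}
A compact set $X$ in $\C^2$ is homeomorphic to a compact set $Y$ in $\C^2$ with $R(Y)=C(Y)$ if and only if $\dim X\leq 2$.
\end{theorem}

The existence statements in these theorems are instances of the following general result, in which no regularity is assumed of $X$.

\begin{theorem}\label{general}
Let $X$ be a compact set in $\C^2$ with $\dim X\leq 2$. Then the homeomorphisms $h$ for which $R\bigl(h(X)\bigr)=C\bigl(h(X)\bigr)$ form a dense $G_\delta$ subset of $\Homeo(\C^2)$.
\end{theorem}

Stated without reference to an embedding, Theorem~\ref{sphere} gives the following.

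\begin{corollary}\label{generators}
On every closed surface $S$ there are two continuous functions $f$ and $g$ such that the functions $p(f,g)/q(f,g)$, with $p$ and $q$ polynomials and $q(f,g)$ zero-free, are dense in $C(S)$.
\end{corollary}

We now describe the background. In the plane, a compact set of dimension at most one can be deformed into a set of area zero, on which rational functions are dense by the Hartogs--Rosenthal theorem. In several variables, one-dimensional sets are flexible even with respect to polynomials. Izzo \cite{Izzo}, using a perturbation theorem of Arosio and Wold \cite{AWold}, showed that every Cantor set lies on an arc that adds nothing but itself to the polynomial hull. The arc is the limit of a sequence of perturbations, each of which confines the hull more closely. The present paper arose from asking how far such a procedure can be carried for two-dimensional sets in $\C^2$.

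Here there are obstructions. By a theorem of Browder \cite{Browder}, no closed orientable surface in $\C^2$ is polynomially convex, so rational functions cannot be replaced by polynomials in Theorem~\ref{sphere}. Rational convexity is tied to symplectic geometry: Duval and Sibony \cite{DS} proved that a smooth totally real surface in $\C^2$ is rationally convex if and only if it is Lagrangian for some K\"ahler form. Singular Lagrangian surfaces were used by Nemirovski and Siegel \cite{NS} to decide which disc bundles over surfaces occur as rationally convex domains in $\C^2$. They were also used by Shafikov and Sukhov \cite{SS} to prove Corollary~\ref{generators}, with smooth $f$ and $g$, for all closed surfaces \emph{except} the sphere and the projective plane. To our knowledge these two cases have remained open, even for continuous functions. The question of whether there is a rationally convex topological sphere in $\C^2$ is attributed to Stout (see \cite{NS}). In $\C^N$ with $N\geq3$ there is much more room, and the topology of rationally convex domains was determined by Cieliebak and Eliashberg \cite{CE}.

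The case of the sphere cannot be settled by smooth constructions. A smoothly embedded two-sphere in a domain of holomorphy in $\C^2$ is null-homologous there (see Nemirovski \cite{Nem}). Since a rationally convex set has a basis of Stein neighborhoods, a rationally convex sphere cannot even be uniformly approximated by smoothly embedded spheres. Gompf \cite{Gompf1,Gompf2} discovered that Freedman's theory gets around this obstruction: a tamely embedded two-complex in a complex surface can be moved, by a small topological isotopy, to a set with a basis of Stein neighborhoods. This is the closest predecessor of Theorem~\ref{general}. Rational convexity is a stronger condition, which involves the whole of $\C^2$, and \cite{NS} shows that the difference is a real one. Our method is not Gompf's, and it does not give his detailed description of the neighborhoods.

The plan of the proof is as follows. We take a complex curve $V$ that is periodic with respect to a very fine lattice. Outside a tubular neighborhood of $V$, the functions $\overline z_1$ and $\overline z_2$ are close to meromorphic functions with poles on $V$. So it is enough to move a given two-complex $L$ off $V$ by a small homeomorphism. One can make $V$ miss $L$ by adding tubes to $V$, but this raises the genus. Rudolph \cite{R84} discovered, however, that in the topological category a complex curve can have genus to spare. We show that the spare handles of $V$ can be slid into the positions where tubes are needed. There are enough of them because their number grows like the fourth power of the inverse lattice spacing, while the number of tubes grows like the square. The use of a finely distributed curve that avoids a given set goes back to work on Lagrangian submanifolds \cite{DS,AGM}.

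\section{The proofs}

We prove Theorem~\ref{general} first, then Theorem~\ref{sphere} and Corollary~\ref{generators}, and finally Theorem~\ref{characterization}.

We identify $\C^2$ with $\R^4$. All cubes have edges parallel to the real coordinate axes. The \emph{displacement} of a homeomorphism $h$ of $\C^2$ is
\[
\disp(h)=\sup_{x\in\C^2}|h(x)-x|.
\]
Note that $\disp(h^{-1})=\disp(h)$ and $\disp(g\circ h)\leq\disp(g)+\disp(h)$.

A \emph{$\Z$-surface} in a smooth closed four-ball $B$ is a compact, connected, orientable, locally flat, properly embedded surface $F$, bounded by a knot in $\partial B$, such that $\pi_1(B\sm F)\cong\Z$. A connected Seifert surface for a knot becomes a $\Z$-surface when its interior is pushed into the ball.

We need two theorems from low-dimensional topology. Part (i) of the first is due to Freedman and part (ii) to Conway and Powell.

\begin{theorem}[{\cite[Theorem~11.7B]{FQ}, \cite[Theorem~1.2]{CP}}]\label{topology}
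Let $K$ be a knot in $\partial B$ with Alexander polynomial one.
\begin{enumerate}
\item[(i)] $K$ bounds a $\Z$-surface of genus zero.
\item[(ii)] If $F_1$ and $F_2$ are $\Z$-surfaces bounded by $K$ and have the same genus $g\geq3$, then there is a homeomorphism of $B$ that is the identity on $\partial B$ and carries $F_1$ onto $F_2$.
\end{enumerate}
\end{theorem}

The second is due to Rudolph. Let $S^3$ be the unit sphere in $\C^2$, and let
\[
\Sigma_n=\{x\in S^3: x_1^n+x_2^n\in[0,\infty)\}
\]
be the fiber surface of the $(n,n)$ torus link.

\begin{theorem}[\cite{R92,R93}]\label{Rudolph}
For some $n$, the interior of $\Sigma_n$ contains a compact, connected, smooth surface of genus three whose boundary is a knot with Alexander polynomial one.
\end{theorem}

Indeed, by \cite{R92} every quasipositive Seifert surface is ambiently isotopic to a subsurface of some $\Sigma_n$. By \cite{R93} the pretzel surface of type $(-3,5,7)$, which has genus one and whose boundary has Alexander polynomial one, is quasipositive. The boundary connected sum of three copies of it is again quasipositive.

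Next we recall some standard facts about adding a handle to a surface. Let $S$ be an oriented, locally flat surface that is a closed subset of an open set $O$ in $\R^4$. A \emph{cord} on $S$ is a smooth path $\alpha:[0,1]\to O$, not necessarily injective, with $\alpha^{-1}(S)=\{0,1\}$. We require that $S$ be smooth near $\alpha(0)$ and $\alpha(1)$, and that $\alpha'(0)$ and $\alpha'(1)$ not be tangent to $S$. Two cords are \emph{homotopic in $O$} if they belong to a smooth one-parameter family of cords in $O$.

Let $D$ be the closed unit disc. A \emph{handle} on $S$ is the image $a$ of a smooth embedding of $[0,1]\times D$ in $O$ with the following two properties. First, each path $[0,1]\times\{\zeta\}$ is a cord; the one with $\zeta=0$ is the \emph{core} of $a$. Second, the surface $S[a]$, obtained from $S$ by removing the two discs $\{0,1\}\times D$ and inserting the tube $[0,1]\times\partial D$, has an orientation that agrees with that of $S$. Every embedded cord is the core of handles lying in arbitrarily small neighborhoods of it. For disjoint handles $a_1,\ldots,a_k$, the surface $S[a_1,\ldots,a_k]$ is defined in the same way.

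The following lemma is due to Hosokawa and Kawauchi \cite{HK} and Boyle \cite{Boyle} for surfaces in the four-sphere. We recall the argument to make clear that it is local.

\begin{lemma}\label{handles}
{\rm(i)} If the cores of two handles $a$ and $b$ on $S$ are homotopic in $O$, then there is a diffeomorphism of $O$ with compact support that carries $S[a]$ onto $S[b]$.

{\rm(ii)} If $F$ is a $\Z$-surface in $B$ and $a$ is a handle on $F$ in $\Int B$, then $F[a]$ is a $\Z$-surface whose genus is one more than that of $F$.
\end{lemma}

\begin{proof}
(i) A generic one-parameter family of arcs in a four-manifold consists of embedded arcs, so the homotopy can be taken to be a family of embedded cords. This family extends to a compactly supported isotopy of $O$ that preserves $S$ and is stationary near the points where $S$ is not smooth. We may therefore assume that $a$ and $b$ have the same core. By uniqueness of tubular neighborhoods, a handle with a given core is determined, up to an isotopy of the same kind, by the field of oriented two-planes that it defines in the three-dimensional normal bundle of the core. At the two ends this field is prescribed by $S$. It is thus a path in the two-sphere with prescribed end points, and any two such paths are homotopic.

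(ii) By van Kampen's theorem, $\pi_1(B\sm F[a])$ is a quotient of $\pi_1(B\sm F)\cong\Z$. By Alexander duality its abelianization is $\Z$.
\end{proof}

We now construct the curve. Let $\Gamma=(\Z+i\Z)^2$, which is the lattice $\Z^4$ in $\R^4$. \emph{Periodic} will mean invariant under translation by $\Gamma$.

\begin{lemma}\label{curve}
There are an entire function $s$ on $\C^2$, a number $\kappa>0$, and a smooth closed four-ball $B$ of diameter less than one with the following properties.
\begin{enumerate}
\item[(i)] The function $|s(z)|e^{-\kappa|z|^2}$ is periodic, and $ds$ has no zeros on the curve $V=\{s=0\}$.
\item[(ii)] $V$ is transverse to $\partial B$, and $V\cap B$ is a $\Z$-surface of genus three whose boundary has Alexander polynomial one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n$ and $F_0\subset\Int\Sigma_n$ be as in Theorem~\ref{Rudolph}, and set $f(x)=x_1^n+x_2^n$. The Fermat curve $\{f=1\}$ consists of the points $f(x)^{-1/n}x$ with $x\in\Int\Sigma_n$. Choose a positive smooth function $\chi$ on $S^3$ such that $f-\chi$, regarded as a function on $\Sigma_n$, is positive on $\Int F_0$, is negative off $F_0$, and has $0$ as a regular value. Then
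\[
B_*=\{tx:x\in S^3,\ 0\leq t\leq\chi(x)^{-1/n}\}
\]
is a smooth ball whose boundary is transverse to the Fermat curve. The part of the curve in $B_*$ is the part lying over $F_0$. When $B_*$ is identified radially with the unit ball, this part becomes $F_0$ with its interior pushed in. So the Fermat curve and the ball $B_*$ satisfy (ii).

Let $\sigma$ and $\wp$ be the Weierstrass functions of the lattice $\Z+i\Z$. The function $|\sigma(\zeta)|e^{-\pi|\zeta|^2/2}$ is invariant under this lattice. For a polynomial $Q$ of degree at most $n$ in each of two variables, set
\[
s_Q(z)=\sigma(z_1)^{2n}\sigma(z_2)^{2n}\,Q\bigl(\wp(z_1),\wp(z_2)\bigr).
\]
Then $s_Q$ is entire and $|s_Q(z)|e^{-n\pi|z|^2}$ is periodic. These functions define a linear system without base points on the torus $\C^2/\Gamma$. By Bertini's theorem, (i) holds with $\kappa=n\pi$ and $s=s_Q$ for a dense set of $Q$.

Choose $\zeta_0$ at which $\wp$ is holomorphic and $\wp'(\zeta_0)\neq0$, and put $c=\wp(\zeta_0)$. For small $\rho>0$, the functions $(\wp(z_j)-c)/\rho$, $j=1,2$, are coordinates near $(\zeta_0,\zeta_0)$, and in these coordinates $B_*$ corresponds to a ball $B$ of diameter less than one. For
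\[
Q_0(\xi_1,\xi_2)=(\xi_1-c)^n+(\xi_2-c)^n-\rho^n,
\]
the zero set of $s_{Q_0}$ is, in these coordinates, the Fermat curve.By transversality, (ii) holds for the zero set of $s_Q$ for all $Q$ near $Q_0$. Choose such a $Q$ for which (i) also holds.
\end{proof}

We fix $s$, $\kappa$, $V$, and $B$ for the rest of the paper. Constants called \emph{absolute} depend only on these and on the four auxiliary choices that follow.

First, enlarge $B$ by a thin collar, in which $V$ is a product, to obtain a ball $B^+$ of diameter less than one. Then $V\cap B^+$ also has the properties in Lemma~\ref{curve}(ii). For $\gamma\in\Gamma$ write $B_\gamma=B+\gamma$ and $B_\gamma^+=B^++\gamma$. The balls $B_\gamma^+$ are pairwise disjoint.

Second, choose a periodic closed tubular neighborhood $T$ of $V$, with projection $p:T\to V$, such that $T\cap B=p^{-1}(V\cap B)$.

Third, choose $\tau\in\R^4$ such that $B^+$ lies in the interior of one of the unit cubes with vertices in $\tau+\Z^4$, the edges of all these cubes miss $V$, and their two-dimensional faces are transverse to $V$. The first condition holds for a nonempty open set of $\tau$. The others hold for almost every $\tau$, by Sard's theorem and periodicity.

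Fourth, choose a $\Z$-surface $F^-$ of genus two in $B$ that coincides with $V$ near $\partial B$. To obtain it, take a slightly smaller ball inside $B$, replace the part of $V$ in that ball by a disc as in Theorem~\ref{topology}(i), and add two handles in the collar between the two balls.

By a \emph{reduction} of $V$ we mean a surface obtained from $V$ by replacing $V\cap B_\gamma$ with $F^-+\gamma$ for finitely many $\gamma$. A reduction is locally flat, and it is oriented so as to agree with $V$ outside the balls.

\begin{lemma}\label{cords}
There is an absolute constant $C_0$ with the following property. Let $V'$ be a reduction of $V$. Let $\alpha$ and $\beta$ be cords on $V'$ that miss all the balls $B_\gamma$ and lie in a Euclidean ball of radius $r$. Then $\alpha$ and $\beta$ are homotopic, as cords on $V'$, in the concentric ball of radius $r+C_0$.
\end{lemma}

\begin{proof}
Set $E=\C^2\sm\Int T$ and $A=\partial T\sm\bigcup_\gamma\Int B_\gamma$. We first show that there is an absolute constant $C$ for which the following holds.
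\begin{quote}
$(*)$ Every path in $E$ with end points in $A$ is homotopic in $E$, with fixed end points, to a path in $A$, by a homotopy that stays within distance $C$ of the original path.
\end{quote}

The function $\kappa|z|^2-\log|s|$ descends to a strictly plurisubharmonic exhaustion function on $(\C^2\sm V)/\Gamma$. By the Morse theory of Andreotti and Frankel \cite{AF}, the compact connected manifold $E/\Gamma$ is therefore obtained from a collar of its boundary by attaching handles of index at least two. In particular, every path in $E/\Gamma$ with end points in the boundary can be deformed into the boundary with its end points fixed.

The set $B\cap E$ is a deformation retract of $B\sm V$, so its fundamental group is generated by the boundary circle of a fiber of $T$. The torus $\partial B\cap\partial T$ contains such a circle. Hence every path in $B\cap\partial T$ with end points in this torus can be deformed within $B\cap E$ into the torus, which is a subset of $A$. It follows that the pair $(E/\Gamma,A/\Gamma)$ is $1$-connected.

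Triangulate this compact pair, deform the one-skeleton into $A/\Gamma$ keeping the part in $A/\Gamma$ fixed, and lift the deformation to $E$. The lifted simplices and the tracks of the lifted deformation have bounded diameter. Since a path can be deformed to an edge path without leaving the simplices that it meets, $(*)$ follows.

For a path $\omega$ in $\C^2\sm V'$ with end points in $A$, let $\langle\omega\rangle$ be the cord that runs radially in a fiber of $T$ from $p(\omega(0))$ to $\omega(0)$, follows $\omega$, and then runs radially to $p(\omega(1))$. (Corners are rounded.) Straighten the ends of $\alpha$ and push the rest of it radially out of $T$. This shows that $\alpha$ is homotopic to $\langle\omega\rangle$ for a path $\omega$ in $E\sm\bigcup_\gamma\Int B_\gamma$ with end points in $A$. The homotopy moves points a bounded distance and avoids the interiors of the $B_\gamma$.

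By $(*)$, $\omega$ is homotopic in $\C^2\sm V$ to a path $\omega'$ in $A$, and the homotopy lies in a concentric open ball whose radius exceeds $r$ by an absolute constant. Let $U$ be the union of this ball and those sets $\Int B_\gamma^+$ that meet it. Each $B_\gamma$ is contained in $U$ or disjoint from $U$. The spaces $U\sm V$ and $U\sm V'$ differ only in that certain translates of $B\sm V$ are replaced by translates of $B\sm F^-$. Both of these pieces have fundamental group $\Z$, and for both the homomorphism from $\pi_1(\partial B\sm V)$ is the abelianization. By van Kampen's theorem, a loop that avoids $V$ and the interiors of the $B_\gamma$ is null-homotopic in $U\sm V$ if and only if it is null-homotopic in $U\sm V'$. Thus $\omega$ is homotopic to $\omega'$ in $U\sm V'$, and $\alpha$ is homotopic to $\langle\omega'\rangle$ as a cord on $V'$.

Shortening $\omega'$ gives a homotopy from $\langle\omega'\rangle$ to $\langle y\rangle$, where $y$ denotes the constant path at the point $y=\omega'(0)$ of $A$. In the same way, $\beta$ is homotopic to $\langle y'\rangle$ for some $y'\in A$. Perturb the segment from $y$ to $y'$ so that it misses $V$, push it radially into $E$, and apply $(*)$. This gives a path in $A$ from $y$ to $y'$, and hence a homotopy from $\langle y\rangle$ to $\langle y'\rangle$. All the homotopies used stay within a bounded distance of the given ball.
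\end{proof}

The next lemma is the heart of the proof. For positive integers $m$ and $M$, subdivide the cube $\tau+[0,mM]^4$ into $m^4$ cubes of side $M$, which we call \emph{blocks}. Let $L(m,M)$ be the union of the two-dimensional faces of the blocks. We call these faces the \emph{squares} of $L(m,M)$.

\begin{lemma}\label{disjunction}
There is an absolute constant $C_1$ such that, for each $m$ and all sufficiently large $M$, there is a homeomorphism $h$ of $\C^2$ with $\disp(h)\leq C_1M$ and $h\bigl(L(m,M)\bigr)\cap V=\emptyset$.
\end{lemma}

\begin{proof}
Write $L=L(m,M)$, and orient its edges and squares. By the choice of $\tau$, the set $L$ misses all the balls $B_\gamma^+$, its edges miss $V$, and its squares are transverse to $V$.

\smallskip
\emph{Step 1: making the intersection numbers zero.}
Each square $\Delta$ is the union of $M^2$ unit squares that are translates of one another by $\Gamma$. So $\Delta$ meets $V$ in at most an absolute constant times $M^2$ points, and its algebraic intersection number with $V$ is $M^2\nu(\Delta)$, where the integer $\nu(\Delta)$ depends only on the oriented direction of $\Delta$. Opposite faces of a three-dimensional cube make cancelling contributions, so $\nu$ is a cocycle on the subdivided cube. It is therefore a coboundary:
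\[
\nu(\Delta)=\sum_e[\Delta:e]\,\lambda(e).
\]
Here the sum is over the edges, $[\Delta:e]$ is the incidence number, and the integers $\lambda(e)$ depend on $m$ but can be taken independent of $M$.

For each edge $e$, choose $|\lambda(e)|M^2$ small round three-dimensional balls that are perpendicular to $e$ and centered at distinct interior points of $e$. Take them so small that they are pairwise disjoint and miss $V$ and the $B_\gamma^+$. The boundary sphere of each of them meets each square containing $e$ transversally in one point, and meets no other square. Orient these spheres so that their total intersection number with $\Delta$ is $-[\Delta:e]\lambda(e)M^2$.

Join each of the spheres to $V$ by a thin handle that lies in the interior of a block having $e$ as an edge. The interior of a block remains connected, and still meets $V$, when the $B_\gamma^+$ and the small three-dimensional balls are removed. So by general position we may take these handles to be pairwise disjoint, to miss the $B_\gamma^+$, and to meet the small balls only in their end discs. They also miss $L$. The union of a small ball and its handle is a three-dimensional ball that meets $V$ in a disc in its boundary. Pushing the discs across these balls, we obtain a diffeomorphism $\varphi$ of $\C^2$ such that $\varphi(V)$ is the union of $V$ and the spheres, joined by the tubes, with corners rounded. It is supported in pairwise disjoint sets of diameter less than $3M$ that miss the $B_\gamma^+$. In particular $\disp(\varphi)\leq3M$.

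Set $L'=\varphi^{-1}(L)$ and $\Delta'=\varphi^{-1}(\Delta)$. Then $L'$ misses the $B_\gamma^+$, and its edges miss $V$. Each $\Delta'$ meets $V$ transversally, with algebraic intersection number zero, in at most $c_mM^2$ points, where $c_m$ does not depend on $M$.

\smallskip
\emph{Step 2: choosing the cords.}
In each $\Delta'$, group the points of $\Delta'\cap V$ into pairs of opposite sign, and join the points of each pair by an arc in the interior of $\Delta'$, the arcs being disjoint. Enumerate the arcs from all the squares as $\alpha_1,\ldots,\alpha_k$, and let $\Delta_j$ be the square with $\alpha_j\subset\Delta_j'$. Each $\alpha_j$ is an embedded cord on $V$.

A block has $24$ squares as faces and contains $M^4$ of the balls $B_\gamma^+$. If $M^4\geq24c_mM^2$, we can therefore choose distinct $\gamma_1,\ldots,\gamma_k\in\Gamma$ such that $B_{\gamma_j}^+$ lies in a block having $\Delta_j$ as a face. Let $V'$ be the reduction of $V$ at the balls $B_{\gamma_1},\ldots,B_{\gamma_k}$. It agrees with $V$ near $L'$. For each $j$, choose an embedded cord $\beta_j$ on $V'$ in $\Int B_{\gamma_j}^+\sm B_{\gamma_j}$. The $2k$ cords $\alpha_j$, $\beta_j$ are pairwise disjoint.

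For a square $\Delta$, let $U_\Delta$ be the open ball of radius $6M$ about the center of $\Delta$. Both $\alpha_j$ and $\beta_j$ lie within distance $4M$ of the center of $\Delta_j$. If $M>C_0$, then Lemma~\ref{cords} gives a homotopy $H_j$ from $\alpha_j$ to $\beta_j$, through cords on $V'$, in $U_{\Delta_j}$. The trace of $H_j$ is two-dimensional, and its end points trace out paths in the smooth part of $V'$. By general position we may assume that $H_j$ misses $\alpha_i$ and $\beta_i$ for all $i\neq j$.

\smallskip
\emph{Step 3: choosing the handles.}
Take a tubular neighborhood of $\Delta_j'$ whose fibers over the end points of $\alpha_j$ lie in $V'$, and let $a_j$ be the part of it over $\alpha_j$. Because the two end points have opposite signs, $a_j$ is a handle on $V'$. Let $b_j$ be a handle on $V'$ in $\Int B_{\gamma_j}^+$ with core $\beta_j$. We take all these handles so thin that they are pairwise disjoint, that $a_j$ meets $L'$ only in $\alpha_j$, that $a_j$ and $b_j$ lie in $U_{\Delta_j}$, and that $a_j$ and $b_j$ miss $H_i$ for $i\neq j$. Every point of $V'\cap L'$ is an end point of some $\alpha_j$, so
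\begin{equation}\label{missed}
V'[a_1,\ldots,a_k]\cap L'=\emptyset.
\end{equation}

By Lemma~\ref{handles}(ii), the part of $V'[b_1,\ldots,b_k]$ in $B_{\gamma_j}^+$ is a $\Z$-surface of genus three. It has the same boundary as the $\Z$-surface $V\cap B_{\gamma_j}^+$, which also has genus three. By Theorem~\ref{topology}(ii) there is a homeomorphism $\theta$ of $\C^2$, equal to the identity outside the balls $B_{\gamma_j}^+$, with
\begin{equation}\label{restored}
\theta\bigl(V'[b_1,\ldots,b_k]\bigr)=V.
\end{equation}
Clearly $\disp(\theta)\leq1$.

\smallskip
\emph{Step 4: sliding the handles.}
Apply Lemma~\ref{handles}(i) in the open set
\[
O_j=U_{\Delta_j}\sm\bigcup_{i\neq j}(a_i\cup b_i),
\]
which contains $a_j$, $b_j$, and $H_j$. We obtain a diffeomorphism $g_j$ of $\C^2$, with compact support in $O_j$, that carries $V'[a_j]$ onto $V'[b_j]$. Since $g_j$ is the identity near all the other handles, it has the same effect when any of them are present. Hence the composition $g$ of $g_1,\ldots,g_k$, taken \emph{in any order}, satisfies
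\begin{equation}\label{slid}
g\bigl(V'[a_1,\ldots,a_k]\bigr)=V'[b_1,\ldots,b_k].
\end{equation}

The centers of the squares lie in $\tau+(M/2)\Z^4$. Say that two squares are of the same class if their centers are congruent modulo $12M\Z^4$. There are at most $24^4$ classes, and the balls $U_\Delta$ belonging to distinct squares of the same class are disjoint. So a composition of maps $g_j$ whose squares $\Delta_j$ are all of the same class has displacement at most $12M$. Composing the $g_j$ one class at a time, we obtain $\disp(g)\leq24^4\cdot12M$.

Set $h=\theta\circ g\circ\varphi^{-1}$. By \eqref{missed}, \eqref{restored}, and \eqref{slid}, the set $h(L)=\theta\bigl(g(L')\bigr)$ misses $V$. Moreover $\disp(h)\leq1+24^4\cdot12M+3M$.
\end{proof}

\begin{lemma}\label{skeleton}
There is an absolute constant $C_2$ with the following property. Let $L$ be the two-skeleton of the subdivision of a cube in $\C^2$ into cubes of side $\vep$, and let $\eta>0$. Then there are a homeomorphism $h$ of $\C^2$ with $\disp(h)\leq C_2\vep$, and rational functions $r_1$ and $r_2$ whose denominators have no zeros on $h(L)$, such that
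\[
|\overline z_j-r_j|<\eta\quad\text{on }h(L),\qquad j=1,2.
\]
\end{lemma}

\begin{proof}
The function $u=\kappa|z|^2-\log|s|$ is smooth and periodic on $\C^2\sm V$. Hence so are the functions
\[
\frac1\kappa\,\frac{\partial u}{\partial z_j}=\overline z_j-\frac{1}{2\kappa s}\,\frac{\partial s}{\partial z_j},\qquad j=1,2.
\]
Let $T'$ be the open tubular neighborhood of $V$ whose fibers have half the radius of those of $T$. Since $(\C^2\sm T')/\Gamma$ is compact, these two functions are bounded in modulus on $\C^2\sm T'$ by an absolute constant $C$.

Let $m^4$ be the number of cubes in the given subdivision. For large $M$, Lemma~\ref{disjunction} gives a homeomorphism that moves $L(m,M)$ to a compact set disjoint from $V$. Follow it by a radial homeomorphism of the fibers of $T$, fixed on $\partial T$, that pushes this compact set out of $T'$. The composition $h_M$ has displacement at most $C_2M$ for an absolute constant $C_2$. Approximating $s$ and its derivatives by polynomials on the compact set $h_M\bigl(L(m,M)\bigr)$, we find rational functions, with denominators free of zeros there, that differ there from $\overline z_1$ and $\overline z_2$ by less than $C+1$.

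There is a map of the form $z\mapsto(\vep/M)z+z_0$ that carries $L(m,M)$ onto $L$. Conjugating $h_M$ by this map gives a homeomorphism $h$ with $\disp(h)\leq C_2\vep$. On $h(L)$ the functions $\overline z_j$ are approximated by rational functions to within $(C+1)\vep/M$, which is less than $\eta$ when $M$ is large.
\end{proof}

It remains to pass from skeletons to arbitrary two-dimensional sets. The following lemma is of a kind familiar in dimension theory.

\begin{lemma}\label{compression}
Let $X$ be a compact set in $\C^2$ with $\dim X\leq2$, and let $\vep>0$. Then there is a cube, subdivided into cubes of side $\vep$, whose two-skeleton $L$ has the following property. For every neighborhood $W$ of $L$ there is a homeomorphism $g$ of $\C^2$ with $\disp(g)\leq4\vep$ and $g(X)\subset W$.
\end{lemma}

\begin{proof}
After a dilation we may assume that $\vep=1$. Let $G$ be the graph consisting of the points of $\R^4$ that have at least three coordinates in $\Z+\frac12$. Since $X$ is compact and nowhere dense, we may assume after a translation that no vertex of $G$ lies in $X$. Take a cube with integer vertices that contains all points within distance $2$ of $X$, and subdivide it into unit cubes.

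We first move $X$ off $G$. For each of the finitely many edges $e$ of $G$ that meet $X$, let $U_e$ be a thin open double cone with axis $e$. We take these convex sets to have diameter at most $2$, to be pairwise disjoint, and to meet $G$ only in the interiors of their own axes. A set of dimension at most two cannot disconnect a connected open subset of $\R^4$ \cite[Chapter~IV]{HW}, so $U_e\sm X$ is connected. Hence there is a smooth arc $e'$ that misses $X$, agrees with $e$ near its end points, and otherwise lies in $U_e$. The arcs $e$ and $e'$ are homotopic in $U_e$ by a homotopy that is stationary near their ends. By general position they are isotopic, so there is a diffeomorphism with compact support in $U_e$ that carries $e'$ onto $e$. The composition $g_1$ of these diffeomorphisms satisfies $\disp(g_1)\leq2$ and $g_1(X)\cap G=\emptyset$.

By compactness there is a $t>0$ such that every point of $g_1(X)$ has at least two coordinates at distance at least $t$ from $\Z+\frac12$. Given $\delta>0$, choose an increasing homeomorphism $\psi$ of $\R$ that fixes the integers and maps every number at distance at least $t$ from $\Z+\frac12$ to within $\delta$ of $\Z$. Let $g_2$ act by $\psi$ in each of the four coordinates. Then $g_2$ preserves every unit cube, so $\disp(g_2)\leq2$. Every point of $g_2\bigl(g_1(X)\bigr)$ lies in the large cube and has two coordinates within $\delta$ of $\Z$, so it is within $2\delta$ of $L$. For small $\delta$ we can take $g=g_2\circ g_1$.
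\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
For $\eta>0$, let $\mathcal U_\eta$ be the set of $h\in\Homeo(\C^2)$ for which there are rational functions $r_1$ and $r_2$, with denominators free of zeros on $h(X)$, such that $|\overline z_j-r_j|<\eta$ on $h(X)$ for $j=1,2$. These conditions persist on a neighborhood of $h(X)$, so $\mathcal U_\eta$ is open. By the Stone--Weierstrass theorem, $R\bigl(h(X)\bigr)=C\bigl(h(X)\bigr)$ if and only if $h$ belongs to $\mathcal U_{1/k}$ for all $k=1,2,\ldots$. By the Baire category theorem it is enough to show that each $\mathcal U_\eta$ is dense.

Fix $h_0\in\Homeo(\C^2)$ and $\vep>0$. Let $L$ be the skeleton given by Lemma~\ref{compression} for the set $h_0(X)$. Let $h$, $r_1$, and $r_2$ be given by Lemma~\ref{skeleton} for $L$ and $\eta$. There is a neighborhood $W$ of $L$ such that on $h(W)$ the denominators of the $r_j$ have no zeros and $|\overline z_j-r_j|<\eta$. By Lemma~\ref{compression} there is a homeomorphism $g$ with $\disp(g)\leq4\vep$ and $g\bigl(h_0(X)\bigr)\subset W$. Then $h\circ g\circ h_0$ belongs to $\mathcal U_\eta$ and differs from $h_0$ by at most $(C_2+4)\vep$ at every point. Since $\vep$ is arbitrary, $\mathcal U_\eta$ is dense.
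\end{proof}

\begin{proof}[Proof of Theorem~\ref{sphere} and Corollary~\ref{generators}]
Apply Theorem~\ref{general} to the given surface. The resulting set $X$ satisfies $R(X)=C(X)$ and hence is rationally convex. Every closed surface $S$ embeds in $\R^4$, so there is a homeomorphism of $S$ onto such a set $X$. Its two complex coordinates are the functions $f$ and $g$ of the corollary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{characterization}]
Sufficiency is contained in Theorem~\ref{general}. Necessity follows from a standard Morse theory argument. Suppose that $R(Y)=C(Y)$. By the cohomological characterization of dimension \cite[Chapter~VIII]{HW}, it is enough to show that the \v Cech cohomology group $\check H^3(Y,F;\Z)$ vanishes for every closed subset $F$ of $Y$.

Let $O_0\subset O_1$ be open neighborhoods of $F$ and $Y$ respectively. Choose a rational function $r$, holomorphic near $Y$, with $|r|<1/2$ on $F$ and $|r|>2$ on $Y\sm O_0$. Since $Y$ is rationally convex, it has a Stein neighborhood $W\subset O_1$ so small that $r$ is holomorphic on $W$ and $\{x\in W:|r(x)|\leq1\}\subset O_0$. Let $\rho$ be a positive, strictly plurisubharmonic exhaustion function on $W$ such that $\rho<1/2$ on $F$ and $v=|r|^2+\rho$ is a Morse function. Choose regular values $c_0<c_1$ of $v$ with $3/4<c_0<1$ and $c_1>\max_Yv$, and set $W_j=\{v\leq c_j\}$. Then
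\[
(Y,F)\subset(W_1,W_0)\subset(O_1,O_0).
\]
The critical points of $v$ have index at most two \cite{AF}, so $H^3(W_1,W_0;\Z)=0$. Thus the restriction map from $H^3(O_1,O_0;\Z)$ to $\check H^3(Y,F;\Z)$ is zero. The latter group is the direct limit of the former as $O_0$ and $O_1$ shrink, so it vanishes. Therefore $\dim Y\leq2$.
\end{proof}

\end{document}
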